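\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\title{Spherical twists and linking numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathcal A}
\newcommand \C {\mathbb C}
\newcommand \D {\mathcal D}
\newcommand \K {\mathbb K}
\newcommand \N {\mathcal N}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Sq {\mathcal S}
\newcommand \T {\mathcal T}
\newcommand \Z {\mathbb Z}
\newcommand \HH {H\!H}
\DeclareMathOperator \Aut {Aut}
\DeclareMathOperator \End {End}
\DeclareMathOperator \Ext {Ext}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Tr {Tr}
\DeclareMathOperator \ch {ch}
\DeclareMathOperator \cone {cone}
\DeclareMathOperator \id {id}
\DeclareMathOperator \ind {ind}
\DeclareMathOperator \len {len}
\DeclareMathOperator \lk {lk}
\DeclareMathOperator \ord {ord}
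\DeclareMathOperator \sdet {sdet}

\newtheorem{bigthm}{Theorem}
\renewcommand \thebigthm {\Alph{bigthm}}
\newtheorem*{cor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
On a Calabi--Yau variety of even dimension, the square of a spherical twist acts trivially on cohomology.  We prove that in dimension at least four these squares have well-defined linking numbers, as pure braids do: in any relation among them, the exponents belonging to each Chern character, taken up to sign, sum to zero.  So the group they generate surjects onto a free abelian group of infinite rank.  We also exhibit Calabi--Yau varieties of every dimension at least four for which the whole group of cohomologically trivial autoequivalences is not finitely generated.
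\end{abstract}

\maketitle

\section*{Introduction}

Seidel and Thomas \cite{st} showed that the twists around a chain of spherical objects generate a braid group.  In even dimension the twists act on cohomology as reflections, and the pure braids act trivially.  But a pure braid has simple invariants of its own: the linking numbers of its strands, one for each pair of roots $\pm v$, which count the squared twists of class $\pm v$ needed to write it.  One would like to know whether these numbers still make sense when all the spherical objects on a variety are allowed at once, and more generally how large the \emph{Torelli group}
\[ \T(X) := \ker\big(\Aut D^b(X) \to \operatorname{GL}(H^*(X,\Q))\big) \]
can be.

For K3 surfaces, Bridgeland \cite{bridgeland} conjectured that $\T(X)$ is the fundamental group of the complement of an arrangement of hyperplanes $v^\perp$ in a period domain, with squared twists as the small loops around the hyperplanes.  This would provide the linking numbers, and would imply that $\T(X)$ is not finitely generated.  Bayer and Bridgeland \cite{bb} proved the conjecture in Picard rank one.  On the mirror side, Sheridan and Smith \cite{ss} found K3 surfaces whose symplectic Torelli group is infinitely generated, and Smirnov \cite{smirnov} found many more using Seiberg--Witten invariants.

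In higher dimensions, the relations among twists have been determined for special configurations, such as chains \cite{st} and pairs \cite{keating,hk}.  For arbitrary configurations there is no comparable description of the stability manifold to appeal to, and we are not aware of a result in the literature.

\subsection*{Linking numbers in higher dimensions}
Let $X$ be a Calabi--Yau variety of even dimension, and let $\Sq(X) \subset \T(X)$ be the subgroup generated by the shift $[2]$ and the squares $T_S^2$ of all spherical twists.  It is normal in $\Aut D^b(X)$.  Let $\Delta$ be the set of Chern characters of spherical objects, modulo sign, and write $e_S$ for the basis element of $\bigoplus_\Delta \Z$ corresponding to $\pm\ch(S)$.

\begin{bigthm} \label{linking}
Let $X$ be a Calabi--Yau variety of even dimension $n \ge 4$.  Then there is a homomorphism
\[ \lk\colon \Sq(X) \to \textstyle\bigoplus_\Delta \Z \]
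with $\lk([2]) = 0$ and $\lk(T_S^2) = e_S$ for every spherical object $S$.
\end{bigthm}

\begin{cor}
Let $X$ be as in Theorem \ref{linking}.
\begin{enumerate}
\item No non-empty product $T_{S_1}^2 \dotsm T_{S_m}^2$ is a shift.
\item The group $\Sq(X)$ is not finitely generated, even as a normal subgroup of $\T(X)$.
\item Either $\T(X)$ is not finitely generated, or $\T(X)/\Sq(X)$ is not finitely presented.
\end{enumerate}
\end{cor}
\noindent Part (1) is immediate.  For (2), note that $\lk$ is surjective and invariant under conjugation by $\T(X)$, and that $\Delta$ is infinite because line bundles are spherical.  Part (3) follows from (2).
\smallskip

The proof starts from the idea that a squared twist becomes trivial in a suitable deformation.  This goes back to Seidel \cite{seidel_lectures} for four-dimensional Dehn twists.  Huybrechts and Thomas \cite{ht} gave the algebraic version, in which a $\P$-twist is the restriction of a spherical twist on the total space of a family, and Siegel \cite{siegel} treated Dehn twists in higher even dimensions by deforming the Fukaya category along a middle-dimensional cycle.  Following them, in \S\ref{deform} we deform $D^b(X)$ along classes in $\HH^n(X)$.  What we add, in \S\ref{orders}, is a way of extracting invariants.  Over a two-dimensional base each $T_S^2$ is trivial away from a line determined by $\ch(S)$, and $\lk$ records the order to which the trivialization degenerates along that line.

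\subsection*{The Torelli group}
Next we show that the first alternative in part (3) does occur.

\begin{bigthm} \label{torelli}
Let $n \ge 4$, and let $X \subset \P^1 \times \P^3 \times \P^{n-2}$ be a very general complete intersection of hypersurfaces of degrees $(1,4,0)$ and $(1,0,n-1)$.  Then $X$ is a Calabi--Yau $n$-fold, and $\T(X)$ is not contained in any finitely generated subgroup of $\Aut D^b(X)$.  In particular neither $\T(X)$ nor $\Aut D^b(X)$ is finitely generated.
\end{bigthm}
\noindent We prove this in \S\ref{fields}, independently of Theorem \ref{linking}.  The use of rational curves on quartic surfaces, and of their branching over the parameter space, is borrowed from Clemens's work on Griffiths groups \cite{clemens}.

We do not prove that $\T(X)$ is infinitely generated for \emph{every} Calabi--Yau variety of even dimension, nor that $\lk$ extends to $\T(X)$.

\subsection*{Conventions}
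Varieties are smooth, connected, and projective over $\C$.  An $n$-fold $X$ is \emph{Calabi--Yau} if $\omega_X \cong \O_X$ and $H^i(\O_X) = 0$ for $0 < i < n$; we fix a trivialization of $\omega_X$.  Functors are derived.  We call $E \in D^b(X)$ \emph{simple} if $\Hom(E,E) = \C$ and $\Ext^{<0}(E,E) = 0$.  By Serre duality we then have $\Ext^{>n}(E,E) = 0$, and the Serre trace $\Tr\colon \Ext^n(E,E) \to \C$ is an isomorphism; we let $h_E$ be the element of trace 1.

\section{Review of twists and Hochschild classes} \label{review}

Let $X$ be a Calabi--Yau $n$-fold.

\subsection*{Spherical twists}
An object $S$ is \emph{spherical} if $\Ext^*(S,S) = \C \oplus \C[-n]$.  By \cite{st} the functor
\[ T_S(E) = \cone\big(\Ext^*(S,E) \otimes S \to E\big) \]
is then an equivalence.  It satisfies $T_S(S) = S[1-n]$, and $\Phi T_S \Phi^{-1} = T_{\Phi(S)}$ for any autoequivalence $\Phi$.  If $n$ is even then the Euler form $\chi$ is symmetric, $\chi(S,S) = 2$, and $T_S$ acts on cohomology as a reflection; see \cite[Ch.~8]{huybrechts}.

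In \S\ref{fields} we need one example of a twist around a spherical functor.

\begin{thm}[{Horja \cite{horja}; see \cite[Thm.~A$'$ and \S1]{adm}}] \label{horja_thm}
Let $j\colon \P^1 \times Z \to X$ be a closed embedding whose normal bundle is pulled back from $\O_{\P^1}(-1)^2$, let
\[ F_k := j_*\big(\O_{\P^1}(k) \boxtimes -\big)\colon D^b(Z) \to D^b(X), \]
and let $R_k$ be its right adjoint.  Then $T_k := \cone(F_k R_k \to \id)$ is an equivalence, and $T_k F_k \cong F_k[-2]$.
\end{thm}

\subsection*{Hochschild classes}
The Hochschild--Kostant--Rosenberg isomorphism gives $\HH^k(X) = \bigoplus_{p+q=k} H^q(\Omega_X^{n-p})$.  Since $h^{0,n-1} = h^{1,n} = 0$, we have
\begin{equation} \label{vanishing}
\HH^{2n-1}(X) = 0 \qquad \text{and} \qquad \HH^{>2n}(X) = 0.
\end{equation}
A class $u \in \HH^n(X)$ acts on each object $E$ by some $u_E \in \Ext^n(E,E)$.  Let $V \subset H^*(X,\Q)$ be the span of the Chern characters of all objects.

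\begin{lem} \label{classes}
For every linear form $\lambda\colon V \to \Q$ there is a $u \in \HH^n(X)$ with $\Tr(u_E) = \lambda(\ch E)$ for all $E$.
\end{lem}
\begin{proof}
The trivialization of $\omega_X$ identifies $\HH^n(X)$ with $\HH_0(X)$, and $\Tr(u_E)$ with the Mukai pairing of $u$ and the Hochschild Chern character of $E$.  This pairing is perfect \cite{cw}.  The Hochschild Chern character corresponds to the usual one in $\bigoplus H^{p,p}(X)$ by \cite{caldararu}, and $V \otimes \C$ injects into the latter space.
\end{proof}

\section{Squared twists via deformations} \label{deform}

In this section and the next, $n \ge 4$ is even.  Let
\[ R = \C[t_1,t_2], \qquad \deg t_i = 2-n, \]
with zero differential.  Fix linear forms $\lambda_1, \lambda_2\colon V \to \Q$, to be specified later, and for $E \in D^b(X)$ put
\[ \ell_E := \lambda_1(\ch E)\, t_1 + \lambda_2(\ch E)\, t_2 \in R. \]

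\subsection*{The deformed category}
Let $\A$ be a minimal, strictly unital $A_\infty$-model of $D^b(X)$, so its morphism spaces are the finite-dimensional spaces $\Ext^*(E,E')$.  For $A_\infty$-categories and twisted complexes we refer to \cite[Ch.~I]{seidel_book}, and for their curved deformations to \cite{lowen}.

\begin{lem} \label{curved}
There is a strictly unital, curved, $R$-linear $A_\infty$-structure $(m_k)_{k \ge 0}$ on the spaces $\Ext^*(E,E') \otimes R$ that reduces to $\A$ modulo $(t_1,t_2)$, and in which a simple object $E$ has curvature $m_0(E) = \ell_E h_E$.
\end{lem}
\begin{proof}
The normalized Hochschild complex of $\A$ computes $\HH^*(X)$.  We want a Maurer--Cartan element $\sum_{I \ne 0} t^I \mu_I$, where $\mu_I$ is a cochain of degree $2 + |I|(n-2)$.  For the two linear terms, take cocycles representing the classes that Lemma \ref{classes} associates to $\lambda_1$ and $\lambda_2$.  The obstructions to finding the terms of order $r \ge 2$ lie in $\HH^{3+r(n-2)}(X)$.  This degree is $2n-1$ if $r=2$, and is at least $3n-3 > 2n$ if $r \ge 3$, so they vanish by \eqref{vanishing}.  On any given inputs only finitely many $\mu_I$ are non-zero, for degree reasons, so the operations are defined over $R$.

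The term of order $r$ in $m_0(E)$ lies in $\Ext^{2+r(n-2)}(E,E)$.  If $E$ is simple then this group vanishes for $r \ge 2$, and the linear term is $\ell_E h_E$ by construction.
\end{proof}

\begin{defn}
A \emph{twisted complex} over $R$ is a finite formal sum $\bigoplus E_i[k_i]$ with an endomorphism $\delta$ of degree 1 that is strictly triangular modulo $(t_1,t_2)$ and satisfies $\sum_{k \ge 0} m_k(\delta, \dotsc, \delta) = 0$.
\end{defn}

The sum is finite, as are those defining the operations on morphisms: the order in $t_1$ and $t_2$ is bounded for degree reasons, and triangularity bounds the number of terms of each order.  Twisted complexes form an \emph{uncurved} $R$-linear $A_\infty$-category with shifts and cones; let $\D$ be its homotopy category.  Reduction modulo $(t_1,t_2)$ is an exact functor $\D \to D^b(X)$.  If it takes $\tilde E$ to $E$ then we call $\tilde E$ a \emph{lift} of $E$.  For example, a simple object with $\ell_E = 0$ has a lift with $\delta = 0$.

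Each complex $\hom(\tilde E, \tilde E')$ is free of finite rank as a graded $R$-module, and its reduction computes $\Ext^*(E,E')$.  Cancelling the non-zero constant entries of its differential one at a time, we get a homotopy equivalence of dg $R$-modules
\begin{equation} \label{minimal}
\hom(\tilde E, \tilde E') \simeq \big(\Ext^*(E,E') \otimes R,\ d\big), \qquad d \equiv 0 \bmod (t_1,t_2).
\end{equation}

\subsection*{Obstructed spherical objects}
Let $S$ be spherical, put $\ell = \ell_S$ and $h = h_S$, and suppose that $\ell \ne 0$.  Choose a second linear form $\ell'$ with $R = \C[\ell,\ell']$.  For $k \ge 1$ the product $m_k(h, \dotsc, h)$ has degree greater than $n$, so it vanishes.  Thus the endomorphisms of $S$ form the commutative algebra $R[h]/h^2$ with curvature $\ell h$, and factorizing the curvature gives a twisted complex
\[ \hat S := \left( S \oplus S[1-n],\ \begin{pmatrix} 0 & h \\ -\ell & 0 \end{pmatrix} \right). \]
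It plays the role of the pushforward of $S$ from the line $\ell = 0$.  Its reduction $\bar S$ sits in an exact triangle
\begin{equation} \label{Sbar}
S \to \bar S \to S[1-n] \xrightarrow{\ \pm h\ } S[1].
\end{equation}
The matrix $\left(\begin{smallmatrix} 0 & 1 \\ 0 & 0 \end{smallmatrix}\right)$ is, up to sign, a null-homotopy of $\ell \cdot \id_{\hat S}$.

\begin{lem} \label{adjunction}
Let $\tilde E$ be a lift of any object $E$.  Then the cohomology modules of $\hom(\hat S, \tilde E)$ and $\hom(\tilde E, \hat S)$ are annihilated by $\ell$, hence are finitely generated over $\C[\ell']$, and the maps
\begin{align*}
\hom(\hat S, \tilde E)/\ell' &\to \hom(\bar S, E) \to \hom(S,E) \\
\hom(\tilde E, \hat S)/\ell' &\to \hom(E, \bar S) \to \hom(E, S[1-n])
\end{align*}
compose to give quasi-isomorphisms.
\end{lem}
\begin{proof}
The first statement follows from the null-homotopy.  The first composite is surjective, and as a graded space its kernel is
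\[ \big(\hom(S,E) \otimes \ell\,\C[\ell]\big) \oplus \big(\hom(S[1-n],E) \otimes \C[\ell]\big). \]
Every term of the differential going from the second summand to the first involves the entry $-\ell \cdot \id_S$ of $\delta$.  By strict unitality only $m_2$ contributes, so this component is multiplication by $\pm\ell$.  It is an isomorphism, so the kernel is acyclic.  For the second composite the argument is the same, with the roles of $S$ and $S[1-n]$ exchanged.
\end{proof}

The following is modelled on \cite[Props.~2.7 and~2.9]{ht}; compare also \cite{siegel}.

\begin{prop} \label{step}
Let $\tilde E$ be a lift of any object $E$.  Then there is an exact triangle in $\D$
\[ U \otimes_{\C[\ell']} \hat S \to \tilde E \to \tilde E', \]
where $\tilde E'$ is a lift of $T_S^2(E)$, and $U$ is a dg $\C[\ell']$-module, free of finite rank, with Euler characteristic $\chi(S,E)$.
\end{prop}
\begin{proof}
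From a two-term free resolution of the cohomology of $\hom(\hat S, \tilde E)$ over $\C[\ell']$, we get a finite free dg module $U$ and a quasi-isomorphism $U \to \hom(\hat S, \tilde E)$.  This is the same as a closed morphism $U \otimes \hat S \to \tilde E$, and we let $\tilde E'$ be its cone.

Since $\ell'$ acts injectively on both $U$ and $\hom(\hat S, \tilde E)$, the map remains a quasi-isomorphism modulo $\ell'$.  So by Lemma \ref{adjunction} the cohomology of $U/\ell'$ is $W := \Ext^*(S,E)$, which gives the Euler characteristic.  Moreover the reduction $E'$ of $\tilde E'$ is the cone on a map $W \otimes \bar S \to E$ whose restriction to $W \otimes S$ is the evaluation map.  The octahedral axiom and \eqref{Sbar} now give an exact triangle
\[ W \otimes S[1-n] \xrightarrow{\ \phi\ } T_S(E) \to E', \]
in which $\phi$ followed by $T_S(E) \to W \otimes S[1]$ is $\pm \id \otimes\, h$.  Hence the map $W[1-n] \to \Ext^*(S, T_S(E))$ corresponding to $\phi$ is injective.  Its target has the same dimension as $W$, because $T_S^{-1}(S)$ is a shift of $S$.  So $\phi$ is the evaluation map for $T_S(E)$, and $E' \cong T_S^2(E)$.
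\end{proof}

\subsection*{The generic fiber}
Let $\K = \C(t_1,t_2)$.  Because $R$ is evenly graded, we can form a $\Z/2$-graded category $\D_\K$ with the same objects as $\D$ and with morphism spaces $H^*\!\hom(-,-) \otimes_R \K$.  The object $\hat S$ is zero there, so the map $\tilde E \to \tilde E'$ of Proposition \ref{step} becomes an isomorphism.

\begin{prop} \label{rigid}
Let $\tilde E_1$ and $\tilde E_2$ be lifts of the same simple object $E$, and let $g\colon \tilde E_1 \to \tilde E_2$ be an even isomorphism in $\D_\K$.  Then
\[ g = e \circ (f + \nu), \]
where $e$ is an isomorphism in $\D$, $f \in \K^*$, and $\nu$ is nilpotent.
\end{prop}
\begin{proof}
Write $H^p = \Ext^p(E,E)$, so $H^p = 0$ unless $0 \le p \le n$, and use the models \eqref{minimal} for the four complexes $\hom(\tilde E_i, \tilde E_j)$.  For degree reasons,
\[ d(H^p) \subset \bigoplus_{r \ge 1} H^{p+1+r(n-2)} \otimes R. \]
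Composition is induced by $R$-bilinear maps of degree zero that reduce to the Yoneda product.  As $R$ is non-positively graded with $R^0 = \C$, these take $H^p \times H^q$ into $H^{\ge p+q} \otimes R$, and $(1,1)$ into $1 + H^{>0} \otimes R$.  Let $\epsilon$ be the coefficient of $1 \in H^0$.  It follows that $\epsilon$ is well-defined on morphisms of $\D_\K$, that it is multiplicative and takes identities to 1, and that a composition of $n+1$ morphisms with $\epsilon = 0$ vanishes.

In particular $f := \epsilon(g)$ is not zero.  Represent $g$ by a cocycle $f \cdot 1 + g_+$ with $g_+ \in H^{>0} \otimes \K$.  We have $d(1) \in H^{n-1} \otimes R$ because $2n-3 > n$, while $d(g_+) \in H^n \otimes \K$.  Hence $d(1) = 0$, and $1$ defines a morphism $e\colon \tilde E_1 \to \tilde E_2$ in $\D$.  Its cone reduces to zero, so is zero by \eqref{minimal}.  Finally $\nu := e^{-1} g - f$ has $\epsilon(\nu) = 0$.
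\end{proof}

\section{Linking numbers via orders of vanishing} \label{orders}

\subsection*{The index}
Let $\Lambda = R_{(t_1)} \subset \K$, a discrete valuation ring with valuation $\ord$.  For a $\Z/2$-graded $\Lambda$-module of finite length, let $\len$ be the length of the even part minus that of the odd part.  If $M$ and $M'$ are finitely generated $\Z/2$-graded $\Lambda$-modules and $\phi\colon M \otimes \K \to M' \otimes \K$ is an even isomorphism, put
\[ \ind(\phi) := \ord(\sdet \phi) + \len(M'_\text{tors}) - \len(M_\text{tors}). \]
Here $\sdet$ is the determinant on the even part divided by that on the odd part, in $\Lambda$-bases of the torsion-free quotients.  The index is additive under composition, and if $\phi$ comes from a map $M \to M'$ then it is $\len$ of the cokernel minus $\len$ of the kernel.

Given a lift $\tilde B$ of an object $B$, and an even isomorphism $g$ in $\D_\K$, let $\ind_B(g)$ be the index of the map that $g$ induces on $H^*\!\hom(\tilde B, -) \otimes_R \Lambda$.  In the situation of Proposition \ref{rigid} we get
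\begin{equation} \label{scalar}
\ind_B(g) = \chi(B,E) \ord(f),
\end{equation}
because $e$ has index zero and $f + \nu$ acts with the single eigenvalue $f$ on a space of Euler characteristic $\chi(B,E)$.  Note that $f$ does not depend on $B$.

\begin{lem} \label{index}
The map $\tilde E \to \tilde E'$ of Proposition \ref{step} satisfies
\[ \ind_B = \begin{cases}
\chi(B,S)\,\chi(S,E) & \text{if $\ell_S$ is a multiple of $t_1$} \\
0 & \text{otherwise.}
\end{cases} \]
\end{lem}
\begin{proof}
The cone is $U \otimes \hat S[1]$, so filtering $U$ we find that the index is
\[ -\chi(S,E) \cdot \len\big(H^*\!\hom(\tilde B, \hat S) \otimes_R \Lambda\big). \]
The module $H^*\!\hom(\tilde B, \hat S)$ is annihilated by $\ell_S$, which settles the second case.  In the first case we can take $\ell' = t_2$, and the length is the alternating rank of this module over $\C[t_2]$.  That is the Euler characteristic of $\hom(\tilde B, \hat S)/t_2$, which by Lemma \ref{adjunction} is $\chi(B, S[1-n]) = -\chi(B,S)$.
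\end{proof}

\subsection*{Test objects}
\begin{lem} \label{dense}
The Chern characters of simple sheaves are Zariski dense in $V$.
\end{lem}
\begin{proof}
Let $F \ne 0$ be a vector bundle, and let $F_N$ be the kernel of a surjection $F \to \O_{x_1} \oplus \dotsb \oplus \O_{x_N}$, where the points $x_i$ are distinct.  Then $F_N^{**} = F$, so $\End(F_N)$ consists of the endomorphisms of $F$ that preserve a chosen hyperplane in each fiber $F|_{x_i}$.  A non-scalar endomorphism of $F$ is non-scalar on a general fiber, so fails to preserve some hyperplane there.  Adding points one at a time, we can therefore make $F_N$ simple for all $N \gg 0$.  Thus the Zariski closure in question contains the line $\ch(F) + \Q \ch(\O_x)$, and in particular $\ch(F)$.  The classes of vector bundles form a semigroup that spans $V$, so they are dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linking}]
We must show that if a word in the $T_S^{\pm 2}$ is isomorphic to an even shift, then for each $\pm v \in \Delta$ the exponents of the letters of class $\pm v$ sum to zero.  We have
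\[ T_S^{-2}\, T_{S'}^2 = T_{S''}^2\, T_S^{-2}, \qquad S'' = T_S^{-2}(S'), \]
and $\ch(S'') = \ch(S')$.  So we can move all the inverses to the right, and write the relation as
\begin{equation} \label{relation}
P \cong P'[2k],
\end{equation}
where $P$ and $P'$ are products of squared twists without inverses.  Let $p$ and $p'$ be the numbers of factors of class $\pm v$ in $P$ and $P'$.  The goal is to show that $p = p'$.

Let $\pm v_1, \dotsc, \pm v_m$ be the other classes that occur.  None of them is proportional to $v$, as they all have square 2.  The form $\chi$ has rank at least $n+1 \ge 5$ on $V$, as one sees from the powers of an ample class.  So each of the following conditions on $(a,b) \in V \times V$ defines a non-empty Zariski open set:
\begin{gather}
\text{$a,b,v$ are linearly independent, and so are $a,b,v,v_i$ for each $i$;} \label{cond1} \\
\chi(v,a) \cdot \big(\chi(a,a)\chi(b,v) - \chi(b,a)\chi(a,v)\big) \ne 0. \label{cond2}
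\end{gather}
By Lemma \ref{dense} we can find simple sheaves $A$ and $B$ whose Chern characters $a$ and $b$ satisfy both.  By \eqref{cond1} we can choose $\lambda_1$ and $\lambda_2$ to vanish on $a$ and $b$ and to satisfy
\[ \lambda_1(v) \ne 0, \qquad \lambda_2(v) = 0, \qquad \lambda_2(v_i) \ne 0 \text{ for all } i. \]
Then $A$ and $B$ have lifts $\tilde A$ and $\tilde B$.  Every spherical object $S$ occurring in \eqref{relation} has $\ell_S \ne 0$, and $\ell_S$ is a multiple of $t_1$ exactly when $\ch(S) = \pm v$.

Starting from $\tilde A$, apply Proposition \ref{step} once for each factor of $P$, and separately once for each factor of $P'$.  We get morphisms
\[ \alpha\colon \tilde A \to \tilde A_P \qquad \text{and} \qquad \alpha'\colon \tilde A \to \tilde A_{P'} \]
to lifts of $P(A)$ and $P'(A)$, both invertible in $\D_\K$.  All the intermediate objects have Chern character $a$, so by Lemma \ref{index} the isomorphism $g = \alpha \circ \alpha'^{-1}$ has
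\begin{align*}
\ind_A(g) &= (p-p')\, \chi(a,v)\, \chi(v,a), \\
\ind_B(g) &= (p-p')\, \chi(b,v)\, \chi(v,a).
\end{align*}
On the other hand, $\tilde A_P$ and $\tilde A_{P'}[2k]$ are lifts of the same simple object $P(A)$, and an even shift has no effect on the index.  So by Proposition \ref{rigid} and \eqref{scalar} there is an $f \in \K^*$ with
\[ \ind_A(g) = \chi(a,a) \ord(f), \qquad \ind_B(g) = \chi(b,a) \ord(f). \]
Thus $\chi(a,a) \ind_B(g) - \chi(b,a) \ind_A(g) = 0$.  But this is $p - p'$ times the left-hand side of \eqref{cond2}, so $p = p'$.
\end{proof}

\begin{rmk}
The proof uses the relation only through its effect on the object $A$.  So an element of $\Sq(X)$ with non-zero linking numbers takes some simple sheaf to an object that is not a shift of it.
\end{rmk}

\section{Infinite generation via fields of definition} \label{fields}

Now let $n \ge 4$ have either parity, and let $X$ be as in Theorem \ref{torelli}.  We take the coefficients of its two equations to be algebraically independent over $\Q$.  By Bertini's theorem and adjunction, $X$ is smooth with trivial canonical bundle.  The middle term of the Koszul resolution of $\O_X$ has degree $-1$ along $\P^1$, so has no cohomology, and it follows that $X$ is Calabi--Yau.  We can write
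\[ X = Y \times_{\P^1} Z, \]
where $Y \to \P^1$ is a pencil of quartic surfaces and $Z \to \P^1$ is a pencil of hypersurfaces of degree $n-1$ in $\P^{n-2}$.  Let $k_0 \subset \C$ be the field generated over $\bar\Q$ by the coefficients of $Y$.

Call $t \in \P^1$ \emph{special} if $Y_t$ and $Z_t$ are smooth, and $Y_t$ contains a curve $C \cong \P^1$ with $\N_{C/Y} = \O(-1)^2$.  We make two claims.

\begin{claim} \label{element}
If $t$ is special then there is a $\Psi_t \in \T(X)$ for which the set of points $x$ with $\Psi_t(\O_x) \not\cong \O_x$ is non-empty and contained in the fiber $X_t$.
\end{claim}

\begin{claim} \label{infinite}
There is a set of special points whose coordinates generate an infinite algebraic extension of $k_0$.
\end{claim}

These imply the theorem.  For suppose that $\T(X)$ lies in a finitely generated subgroup of $\Aut D^b(X)$.  The generators are given by Fourier--Mukai kernels \cite[Thm.~5.14]{huybrechts}, and these, together with $X$, are defined over a finitely generated extension $k \subset \C$ of $k_0$.  So $\Aut(\C/k)$ fixes every element of $\T(X)$ up to isomorphism.  By Claim \ref{element} it fixes every special point, so they all lie in $\P^1(k)$.  But the algebraic closure of $k_0$ in $k$ is a finite extension, contradicting Claim \ref{infinite}.

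\begin{proof}[Proof of Claim \ref{element}]
The projection $X \to Y$ is smooth over $Y_t$, so Theorem \ref{horja_thm} applies to $j\colon C \times Z_t \to X$.  We take the commutator
\[ \Psi_t := T_0\, T_{-1}\, T_0^{-1}\, T_{-1}^{-1}. \]
The cohomology sheaves of the kernel of $j^! j_*$ are the exterior powers of the normal bundle, placed on the diagonal \cite[\S1]{adm}.  So with $m = l-k$, the class in K-theory of the kernel of $R_k F_l$ is that of the diagonal multiplied by
\[ \chi(\O_C(m)) - 2\chi(\O_C(m-1)) + \chi(\O_C(m-2)) = 0. \]
Hence $R_k F_l$ is zero on cohomology.  The operators $T_k = 1 - F_k R_k$ on $H^*(X,\Q)$ therefore commute, and $\Psi_t \in \T(X)$.

Next we check that $\Psi_t$ is not the identity.  From $j^! \O_X = \O_C(-2) \boxtimes \O_{Z_t}[-2]$ we get $R_{-1}(\O_X) = 0$ and $R_0(\O_X) = \O_{Z_t}[-3]$.  Put $E = F_{-1}(\O_{Z_t})$ and $G = T_0(\O_X)$.  Then $T_{-1}(\O_X) = \O_X$, and
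\[ \Ext^*(E,G) = \Ext^*(E, F_0(\O_{Z_t})[-2]), \]
which is non-zero because there are non-zero maps $\O_C(-1) \to \O_C$.  If $T_0$ and $T_{-1}$ commuted, we would have $T_{-1}(G) \cong G$.  Since $T_{-1}(E) \cong E[-2]$, the non-zero finite-dimensional graded space $\Ext^*(E,G)$ would then be isomorphic to its own shift by 2, which is impossible.

The kernel of $\Psi_t$ agrees with $\O_\Delta$ outside $(C \times Z_t)^2$, so $\Psi_t(\O_x) \cong \O_x$ for $x \notin X_t$.  If this held for all $x \in X$, then $\Psi_t$ would be given by tensoring with a line bundle \cite[Cor.~5.23]{huybrechts}.  That line bundle would be trivial outside $C \times Z_t$, which has codimension 2, so $\Psi_t$ would be the identity.
\end{proof}

\begin{proof}[Proof of Claim \ref{infinite}]
Let $I_d$ be the scheme of pairs $(C,Q)$, where $Q$ is a smooth quartic surface and $C \subset Q$ is a smooth rational curve of degree $d$.  It is non-empty for every $d \ge 1$ by Mori \cite{mori}.  Since $\N_{C/Q} = \O(-2)$ has $h^0 = 0$ and $h^1 = 1$, the projection $I_d \to |\O_{\P^3}(4)| = \P^{34}$ is unramified, and $I_d$ has dimension at least 33 at every point.  The class of $C$ is not proportional to the hyperplane class, so it fails to stay of type $(1,1)$ in some first-order deformation of the quartic.  Hence $I_d$ is smooth of dimension 33.

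Let $D_d \subset \P^{34}$ be the closure of the image of one component of $I_d$.  It is an irreducible hypersurface defined over $\bar\Q$.  It is invariant under $\operatorname{PGL}_4$, so it is not a hyperplane.  A very general quartic in $D_d$ has Picard rank 2, so contains at most two smooth rational curves, as each spans an extremal ray of the cone of curves.  Thus infinitely many of the $D_d$ are distinct.

Our pencil $Y$ is generic over $\bar\Q$, so it meets $D_d$ transversely, at smooth points in the image of the chosen component.  At such a point $t$ the curve $C$ has no first-order deformations in $Y$.  As $\N_{C/Y}$ has degree $-2$, it is $\O(-1)^2$.  Moreover $t$ is algebraic over $k_0$, and the coefficients of $Z$ are algebraically independent over $k_0$, so $Z_t$ is smooth.  Thus all these points are special.

Now $k_0$ is the function field of the affine space of pairs of quartic forms.  If the coordinates of all these points lay in one finite extension of $k_0$, then their monodromy would be trivial around all but finitely many hypersurfaces in that affine space.  But since $D_d$ is not a hyperplane, the pairs spanning a line tangent to $D_d$ form a hypersurface, and a small loop around it exchanges two of the points of intersection.  Distinct $D_d$ give distinct hypersurfaces: their sections by a general plane are distinct irreducible curves, which have distinct dual curves.  So the extension is infinite.
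\end{proof}

\end{document}
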